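\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}

\begin{document}

\begin{center}
{\large\bf Double scaling limit of spread-out percolation,\\
and the percolation field theory in dimensions 4 and 5}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study continuum percolation in dimension $2\le d\le5$, when each vertex has about $N$ potential neighbours, in a window of width $N^{-2/(6-d)}$ around the critical point. We show that the rescaled connectivity functions converge along subsequences to a Euclidean invariant continuum theory. This theory is asymptotically free, it has a critical point where its susceptibility diverges, and it violates the mean-field scaling relations there. Interacting limits were known for $d\le3$. The new cases are $d=4$ and $d=5$, where the field theory needs an infinite mass renormalization. We do not prove that the limit is independent of the subsequence.
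\end{abstract}

\tableofcontents

\section{Introduction}

This article is about percolation with a long range of connection, very close to its critical point.

When the range tends to infinity at a fixed subcritical mean degree, clusters become branching random walks. The field theory of percolation \cite{HLHD} predicts that, below six dimensions, this description fails in a small window around the critical point, and is replaced there by an interacting continuum theory with a cubic vertex. Such limits have been constructed for $d\le3$ \cite{LZ,LPZ}. As far as we know, their existence for $d=4,5$ was open, and we prove it here.

The idea is to avoid any expansion around the mean-field critical point. We follow an exact equation for the growth of one cluster, and use the susceptibility as the time variable. The divergent counterterm then never has to be computed.

The main result is theorem \ref{main}.

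\subsubsection*{Example: dimension 0}

Join each pair of $N$ vertices with probability $\la/N$. The branching process approximation breaks down when $|\la-1|\sim N^{-1/3}$. The large clusters then have size $N^{2/3}$, and their limit is the multiplicative coalescent \cite{Aldous}.

\subsubsection*{Higher dimensions}

In dimension $d<6$, the corresponding scales are given by
\begin{equation}
\eps=N^{-1/(6-d)} .
\end{equation}
The window has width $\eps^2$, lengths are of order $\eps^{-1}$ times the range, and cluster sizes are of order $\eps^{-4}$. For $d=4$ these scales are $N^{-1}$, $N^{1/2}$, $N^2$. For $d=5$ they are $N^{-2}$, $N$, $N^4$.

\subsection{Percolation point of view}

Fix $2\le d\le5$, and a bounded radial probability density $D$ supported in the unit ball of $\R^d$. Put $\sigma^2=\int|x|^2D(x)dx$. Constants $c,C>0$ depend only on $d$ and $D$, unless we say otherwise.

The vertices form a Poisson process of intensity $N\ge1$. For each pair $\{x,y\}$, independently, an edge is born at rate $D(x-y)/N$. At time $\la$, it is thus present with probability $1-e^{-\la D(x-y)/N}$. This is the spread-out random connection model. Dilating space by $N^{1/d}$ gives unit intensity and range $N^{1/d}$.

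Let $\cC(x)$ be the vertex set of the cluster of $x$, after a vertex has been added at $x$. The two-point measure, the susceptibility and the critical point are
\begin{equation}
\Gamma=\E\sum_{y\in\cC(0)}\delta_y,\qquad \chi=\E|\cC(0)|,\qquad
\la_c=\inf\{\la:\PP(|\cC(0)|=\infty)>0\}.
\end{equation}

Penrose \cite{Penrose} proved that the critical mean degree tends to $1$ in the spread-out limit. For $d>6$ and large range, the critical behaviour is mean-field \cite{HS,HHLM,DP}. For $d=2,3$, Lalley and Zheng \cite{LZ} showed that a cluster of a related lattice model, explored as an epidemic, converges to a super-Brownian motion killed by its own local time. This limit has a phase transition \cite{LPZ}, and the order of the shift of the lattice critical point was found in \cite{FP,Hong1}.

For $d\ge4$, super-Brownian motion has no local time, so this construction is not available. In these dimensions, Hong obtained lower bounds on the lattice critical point \cite{Hong2}, and convergence to a super-Brownian motion with drift \cite{Hong3}, which is a limit without interaction.

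\subsubsection{Double scaling limit}

We let $N\to\infty$ and $\la\to\la_c$ together, with $t$ fixed in
\begin{equation}
\boxed{\ \la=\la_c+t\,\eps^2\ }
\end{equation}
To a cluster we associate the measure $\mu_\cC=\eps^4\sum_{x\in\cC}\delta_{\eps x}$. For $n\ge2$ and $f_i\in C_c(\R^d)$, the correlators are
\begin{equation}
S_n^N(f_1,\dots,f_n)=\E\sum_{\cC}\prod_{i=1}^n\mu_\cC(f_i).
\end{equation}
By Mecke's formula, recalled below, and $N\eps^{-d}=\eps^{-6}$, we have
\begin{equation}\label{SW}
S_n^N(f_1,\dots,f_n)=\int dx\,f_1(x)\int\prod_{i=2}^nf_i(x+y_i)\,W_n^N(dy),
\end{equation}
where
\begin{equation}
W_n^N=\eps^{4n-6}\ \E\sum_{x_2,\dots,x_n\in\cC(0)}\delta_{(\eps x_2,\dots,\eps x_n)} .
\end{equation}

\subsection{Field theory point of view}

Suppose that the $W_n^N$ have limits $W_n$, of total masses $|W_n|$. The susceptibility, the correlation length and the vertex factor of the limit are
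\begin{equation}
X=|W_2|,\qquad \xi^2=\frac1X\int|y|^2\,W_2(dy),\qquad V=\frac{|W_3|}{X^3}.
\end{equation}
At tree level, which is the theory of super-Brownian motion, one has
\begin{equation}\label{treelevel}
W_2=\Big(-\frac{\sigma^2}{2d}\Delta+\frac1X\Big)^{-1},\qquad \xi^2=\sigma^2X,\qquad V=1.
\end{equation}
Each loop comes with a factor $X^{3-d/2}$. The loop expansion is known to high order, see for instance \cite{Gracey}. It also requires a mass counterterm, which diverges logarithmically for $d=4$ and linearly for $d=5$.

The problem is to show that the limits exist beyond perturbation theory, and that they are not given by \eqref{treelevel}. Brydges, Fr\"ohlich and Sokal \cite{BFS} solved the analogous problem for $\phi^4_3$, along subsequences, by correlation inequalities. Our result is of the same type. It holds at arbitrarily strong coupling, up to the critical point of the limit.

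\section{The loop equation}

\subsection{Basic tools}

We use three standard facts about the random connection model. They remain true in a subregion of $\R^d$, and for a non-constant intensity bounded by $N$.

\begin{theorem}[see \cite{HHLM}]\label{tools}
\leavevmode
\begin{enumerate}
\item[(i)] {\rm Mecke's formula.} The expectation of a sum over vertices $x$ is the integral, against $N\,dx$, of the expectation with a vertex added at $x$. The same holds for tuples of distinct vertices.
\item[(ii)] {\rm BK inequality.} Consider increasing events witnessed by finite subgraphs. The probability that they have witnesses sharing no edge and no Poisson vertex is at most the product of their probabilities. Added vertices may be shared.
\item[(iii)] {\rm Conditioning on a cluster.} Given a finite cluster $\cC=\cC(x)$, the rest of the graph is the same model with intensity $Ne^{-\la D_\cC(z)/N}$, where
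\[
D_\cC(z)=\sum_{u\in\cC}D(z-u).
\]
\end{enumerate}
\end{theorem}

\begin{lemma}\label{var}
Let $\psi(x,\cC)\ge0$ be increasing in $\cC$, and $\varphi(\cC)=\sum_{x\in\cC}\psi(x,\cC)$. If the clusters are finite and $\sum_\cC\varphi(\cC)$ is integrable, then
\[
{\rm Var}\sum_\cC\varphi(\cC)\le\E\sum_\cC\varphi(\cC)^2 .
\]
\end{lemma}

\begin{proof}
The off-diagonal part of the square is $\sum_x\psi(x,\cC(x))\sum_{\cC\ne\cC(x)}\varphi(\cC)$. Apply (i) to $x$, and then (iii). The inner sum is an increasing function of a thinned graph, so its conditional mean is at most $\E\sum_\cC\varphi(\cC)$.
\end{proof}

\subsection{Tree graphs and sprinkling}

Facts (i) and (ii) give the tree-graph bounds of Aizenman and Newman \cite{AN}. The measure $\E\sum_{x_1,\dots,x_k\in\cC(0)}\delta_{(x_1,\dots,x_k)}$ is at most the sum over binary trees with leaves $0,x_1,\dots,x_k$, with a factor $\Gamma$ on each edge. Coinciding points are accounted for by the atom of $\Gamma$ at $0$. In particular
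\begin{equation}\label{tg}
\E|\cC(0)|^k\le(2k-3)!!\ \chi^{2k-1}.
\end{equation}

Let $K=D*\Gamma$. It is a radial function of integral $\chi$, equal to $D$ at $\la=0$. Looking at the first edge of a path gives
\begin{equation}\label{first}
\Gamma\le\delta_0+\la K .
\end{equation}
Now cut a self-avoiding path of time $\la+\delta$ at the edges born after time $\la$. The pieces are vertex-disjoint, so (i) and (ii) give
\begin{equation}\label{geom}
K_{\la+\delta}\le\sum_{n\ge1}\delta^{n-1}K_\la^{*n}.
\end{equation}
Hence $1/\chi$, set to $0$ where $\chi=\infty$, is nonincreasing and $1$-Lipschitz on $[0,\infty)$. It equals $1$ at $\la=0$, and vanishes for $\la\ge\la_c$. Since $\Gamma$ increases with $\la$, it is continuous in total variation where $\chi<\infty$.

In the rest of this section $\chi<\infty$. Edges have length at most $1$, so all spatial moments are finite by \eqref{tg}.

\subsection{Pruning}

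Define the energy of a finite set, the triangle, and the one-loop factor by
\begin{equation}
\cE(\cC)=\sum_{u,w\in\cC}(D*\Gamma*D)(u-w),\qquad
T=\|D*D*\Gamma^{*3}\|_\infty,\qquad \gamma=\frac{\la T}N .
\end{equation}
The tree-graph bounds with $k=2$ and $k=3$ give
\begin{equation}\label{energy}
\E\,\cE(\cC(0))\le\chi T,\qquad \E\big[|\cC(0)|\,\cE(\cC(0))\big]\le3\chi^3T .
\end{equation}

Fix a finite set $\cC$. Let $\cC'=\cC'(v)$ be the cluster of an added vertex $v$ in an independent copy of the graph. Delete each vertex $z$ of this copy, including $v$, independently with probability $1-e^{-\la D_\cC(z)/N}$. Let $\cC''=\cC''(v)$ be the cluster of $v$ afterwards. It is empty if $v$ is deleted.

Call $x\in\cC'$ {\em damaged} if some self-avoiding path from $v$ to $x$ contains a deleted vertex. Every vertex of $\cC'\setminus\cC''$ is damaged. The following estimate is the argument behind the triangle condition of \cite{AN}.

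\begin{lemma}\label{prune}
\[
\int D_\cC(v)\ \E\,\#\{\text{damaged vertices of }\cC'(v)\}\ dv\le\frac{\la\chi}N\,\cE(\cC).
\]
\end{lemma}

\begin{proof}
Sum over the deleted vertex $z$, and split the path at $z$. The deletion probability is at most $\la D_\cC(z)/N$. By (i) and (ii), the expectation is at most $(\la\chi/N)(\Gamma*D_\cC)(v)$. Finally, $\int D_\cC\,(\Gamma*D_\cC)=\cE(\cC)$.
\end{proof}

Taking $\cC=\cC(0)$ and using \eqref{energy}, we get
\begin{equation}\label{loss}
\E\int D_\cC(v)\,\big(|\cC'|-|\cC''|\big)\,dv\le\gamma\chi^2 .
\end{equation}

\subsection{The equation}

The cluster $\cC=\cC(0)$ absorbs the cluster of an outside vertex $v$ at rate $D_\cC(v)/N$. By (iii) and (i), for any function $F$ of finite sets bounded by a power of the size, $\E F(\cC)$ is absolutely continuous in $\la$, and
\begin{equation}\label{loop}
\boxed{\ \frac d{d\la}\E F(\cC)=\E\int D_\cC(v)\,\big[F(\cC\cup\cC'')-F(\cC)\big]\,dv\ }
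\end{equation}
Here and below, derivatives are meant almost everywhere, and are also written with a dot.

Replacing $\cC''$ by $\cC'$ would give the tree-level equation. Choose $F$ additive over the vertices, and use \eqref{loss}:
\begin{equation}\label{Kdot}
\dot K=K*K-H,\qquad 0\le H\le K*K,\qquad \int H\le\gamma\chi^2 .
\end{equation}
In particular
\begin{equation}\label{chidot}
(1-\gamma)\chi^2\le\dot\chi\le\chi^2 .
\end{equation}

\section{Weak coupling}

We define the coupling constant in terms of the true susceptibility:
\begin{equation}
g=\frac{\chi^{3-d/2}}N=(\eps^2\chi)^{3-d/2}.
\end{equation}
Locating a critical window through the susceptibility is an idea of \cite{BCHSS}. We shall use the two-point function at one scale as the step of a random walk at the next scale, in the spirit of \cite{DP}. Approximate flow equations for cluster moments were used in \cite{Hut2}.

\subsection{Two-point function}

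Let $m_j=\int|x|^jK(x)\,dx$.

\begin{proposition}\label{weak}
There is $g_0>0$ such that, if $g\le g_0$, then $\la\le2$, $\gamma\le\min(Cg,1/10)$, and
\[
\|K\|_{3/2}\le C\chi^{1-d/6},\qquad T\le C\chi^{3-d/2},\qquad
\Big|\frac{m_2}{\chi^2}-\sigma^2\Big|\le C\sqrt g,\qquad m_4\le C\chi^3 .
\]
\end{proposition}

\begin{proof}
Suppose that $\gamma\le Ag$ on $[0,\la]$ for some $A$, and that $\theta=Ag(\la)$ is at most a small constant $\theta_0\le1/10$. Neither $\theta_0$ nor the constants of steps 1--4 will depend on $A$.

By \eqref{chidot}, $\la\le2$, and we can use $s=\ln\chi$ as a variable, with $d\la\le2\,ds/\chi$. Since $g$ is proportional to $e^{(3-d/2)s}$ and $d\le5$,
\begin{equation}\label{sum}
\int\gamma\,ds\le2\theta,\qquad \int\sqrt\gamma\,ds\le4\sqrt\theta .
\end{equation}

{\em Step 1: moments.} Put $y_j=m_j/\chi^2$. By symmetry,
\[
\int|x|^2K*K=2\chi m_2,\qquad \int|x|^4K*K\le2\chi m_4+6m_2^2 .
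\]
So \eqref{Kdot} and \eqref{chidot} give
\[
\frac{dy_2}{ds}\le4\gamma y_2,\qquad \frac{dy_4}{ds}\le4\gamma y_4+12\,y_2^2\,\chi .
\]
By \eqref{sum}, $y_2\le\sigma^2e^{8\theta}$ and $m_4\le C\chi^3$. Next, by Cauchy--Schwarz,
\[
\int|x|^2H\le\Big(\int H\Big)^{1/2}\Big(\int|x|^4K*K\Big)^{1/2}\le C\sqrt\gamma\,\chi^3 .
\]
With $\dot\chi\le\chi^2$, this gives $dy_2/ds\ge-C\sqrt\gamma$. Hence $|y_2-\sigma^2|\le C\sqrt\theta$. We take $\theta_0$ so small that $y_2\ge\sigma^2/2$.

{\em Step 2: convolution powers.} Let $\rho=K/\chi$. By step 1 and the Paley--Zygmund inequality, $\rho$ gives mass at least $c$ to $\{|x|\ge c\sqrt\chi\}$. For $d\ge2$, the Fourier transform of the uniform law on the unit sphere has modulus at most $1-c\min(|k|^2,1)$. Since $\rho$ is radial,
\[
|\hat\rho(k)|\le1-c\min(\chi|k|^2,1).
\]
Split the Fourier inversion integral at $\chi|k|^2=1$, and use the Hausdorff--Young inequality $\|\hat\rho\|_3\le C\|\rho\|_{3/2}$. For $n\ge3$ we find
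\[
\|\rho^{*n}\|_\infty\le C(n\chi)^{-d/2}+Ce^{-cn}\|\rho\|_{3/2}^3 .
\]
A probability density $f$ satisfies $\|f\|_{3/2}\le\|f\|_\infty^{1/3}$. Thus, with $\nu=\chi^{d/6}\|\rho\|_{3/2}$,
\begin{equation}\label{powers}
\chi^{d/6}\|\rho^{*n}\|_{3/2}\le Cn^{-d/6}+Ce^{-cn}\nu .
\end{equation}
This also holds for $n=1,2$, by Young's inequality.

{\em Step 3: change of scale.} Let $L$ be large. If $\chi\le L$, then $\nu\le L^{d/6}\|D\|_{3/2}$. Otherwise, choose $\la_1=\la-\delta$ at which the susceptibility is $\chi_1=\chi/L$. By \eqref{chidot},
\begin{equation}\label{delta}
1-\frac1L\le\delta\chi_1\le\frac{1-1/L}{1-\theta}.
\end{equation}
If $\theta_0\le1/(2L)$, the right side is at most $1-1/(2L)$. Insert \eqref{powers}, at $\la_1$, into \eqref{geom}:
\[
\nu(\la)\le L^{d/6-1}\sum_{n\ge1}\Big(1-\frac1{2L}\Big)^{n-1}\big(Cn^{-d/6}+Ce^{-cn}\nu(\la_1)\big)
\le C+CL^{d/6-1}\nu(\la_1).
\]
The constants do not depend on $L$. Since $d<6$, we can fix $L$ so that $CL^{d/6-1}\le1/2$, and then fix $\theta_0$. Iterating down to $\chi\le L$ gives $\nu\le C$.

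{\em Step 4: the triangle.} By \eqref{first} and Young's inequality,
\[
T\le C(1+\|K\|_{3/2})^3\le C\chi^{3-d/2}.
\]
Thus $\gamma\le A_0g$, with $A_0$ independent of $A$.

Now take $A=2A_0$ and $g_0=\theta_0/A$. The ratio $\gamma/g$ is continuous and vanishes at $\la=0$. By step 4, it cannot reach $2A_0$ while $g\le g_0$. So the initial assumption holds in all of this range.
\end{proof}

\subsection{Three-point function and length of paths}

For $x\in\cC(0)$, let $r(x)$ be the largest distance from the root $0$ reached by any self-avoiding path from $0$ to $x$.

\begin{lemma}\label{three}
If $g\le g_0$, then
\[
(1-C\sqrt g)\,\chi^3\le\E|\cC(0)|^2\le\chi^3,\qquad
m_*:=\E\sum_{x\in\cC(0)}r(x)^4\le C\chi^3 .
\]
\end{lemma}

\begin{proof}
Use \eqref{loop} with $F=|\cC|^2$. With $\cC'$ in place of $\cC''$, the right side would be $3\chi\,\E|\cC|^2$. By Cauchy--Schwarz, \eqref{loss} and \eqref{tg}, the difference is at most
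\begin{align*}
2\,\E\int D_\cC\,(|\cC|+|\cC'|)(|\cC'|-|\cC''|)\,dv
&\le2\sqrt\gamma\,\chi\ \Big(\E\,|\cC|\,|\cC'|\,(|\cC|+|\cC'|)^2\Big)^{1/2}\\
&\le C\sqrt\gamma\,\chi^4 .
\end{align*}
So $\E|\cC|^2/\chi^3$, which starts at $1$, has $s$-derivative at least $-C\sqrt\gamma$. This proves the lower bound. The upper bound is \eqref{tg}.

Now fix $h>0$. A vertex $x$ can enter the set $\{r>h\}$ only at the birth of an edge $uv$ joining two vertex-disjoint paths, from $0$ to $u$ and from $v$ to $x$, one of which leaves the ball of radius $h$. Apply (i) and (ii) in each of the two cases, and integrate against $4h^3dh$:
\[
\dot m_*\le\chi m_*+\int K(v)\ \E\sum_{x\in\cC(0)}(|v|+r(x))^4\,dv\le\tfrac52\chi m_*+C\chi m_4 .
\]
We used $(|v|+r)^4\le\frac32r^4+C|v|^4$. Since $\gamma\le1/10$, we get $dm_*/ds\le\frac{25}9m_*+Ce^{3s}$. As $25/9<3$, this gives $m_*\le Ce^{3s}$.
\end{proof}

\subsection{Tree-level limit}

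\begin{lemma}\label{free}
Along any sequence with $g\to0$ and $\chi\to\infty$,
\[
\frac1\chi\,\hat\Gamma(k/\sqrt\chi)\longrightarrow\frac1{1+\sigma^2|k|^2/2d}.
\]
\end{lemma}

\begin{proof}
We may replace $\Gamma/\chi$ by $\rho$. Fix any $L>1$, and take $\la_1$ with $\chi_1=\chi/L$. By \eqref{delta}, $\delta\chi_1\to1-1/L$. The two sides of \eqref{geom}, applied from $\la_1$ to $\la$, then have masses $\chi$ and $(1+o(1))\chi$. Therefore
\[
\hat\rho=\frac{\hat\rho_1/L}{1-(1-1/L)\hat\rho_1}+o(1).
\]
By proposition \ref{weak}, $\hat\rho_1(k/\sqrt\chi)=1-\sigma^2|k|^2/(2dL)+O(|k|^4L^{-2})+o(1)$. It remains to let $L\to\infty$.
\end{proof}

The limit law is that of a Brownian motion at an exponential time, so its density is positive everywhere.

\section{The critical point}

We now show that the graph percolates within a time $O(\eps^2)$ after the end of the weak coupling regime. As in \cite{Penrose}, we compare with a planar percolation of blocks. The role of the vertices is played here by whole subcritical clusters, of which there are about $1/g$ large ones in each block.

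\subsection{Thick clusters}

Let $\ell=\sqrt\chi$. A {\em block} is a cube of side $\ell$. Note that
\begin{equation}\label{count}
N\ell^d=\chi^3/g .
\end{equation}

\begin{lemma}\label{thick}
There are positive constants $a,b,c_1,R$ with the following property. If $g$ is small enough and $\chi$ large enough, then for every block $B$ and every $v$ within distance $2\ell$ of $B$, the event
\[
|\cC(v)\cap B|\ge3a\chi^2,\qquad \cE(\cC(v))\le b\chi^{5-d/2},\qquad
\#\{x\in\cC(v):r(x)>R\ell\}\le a\chi^2
\]
has probability at least $c_1/\chi$. Here $r$ is measured from the root $v$.
\end{lemma}

\begin{proof}
Let $Z=|\cC(v)\cap B|$. By lemma \ref{three}, the tree-graph bound for $k=2$ exceeds the true measure by a mass at most $C\sqrt g\,\chi^3$. Together with lemma \ref{free}, this gives
\[
\E Z^2\ge\int\Gamma(dz)\,\Gamma(B-v-z)^2-C\sqrt g\,\chi^3\ge c\chi^3 .
\]
Take $3a=c/2$. Since $\E Z\le\chi$, we have $\E[Z^2;Z\ge3a\chi^2]\ge c\chi^3/2$. Since $\E Z^4\le15\chi^7$, Cauchy--Schwarz gives $\PP(Z\ge3a\chi^2)\ge3c_1/\chi$ for some $c_1>0$.

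By \eqref{energy}, the probability that the first condition holds and the second fails is at most $C/(ab\chi)$. By lemma \ref{three}, the third fails with probability at most $C/(aR^4\chi)$. Choose $b$ and $R$ so that both bounds are at most $c_1/\chi$.
\end{proof}

Call a finite set {\em thick in $B$} if it contains a set $U\subset B$ with
\begin{equation}
|U|\ge a\chi^2,\qquad \cE(U)\le b\chi^{5-d/2}.
\end{equation}
This property is increasing.

\subsection{Blocks}

\begin{theorem}\label{perc}
If $g(\la)$ is small enough and $\chi(\la)$ is large enough, then
\[
\la\le\la_c\le\la+\frac1{g\chi}.
\]
\end{theorem}

\begin{proof}
The first inequality holds because $\chi<\infty$. For the second, arrange blocks in a planar grid indexed by $\mathbb Z^2$. Let $\Lambda_B$ be the set of points within distance $(R+2)\ell$ of $B$. A {\em $B$-cluster} is a cluster of the graph at time $\la$ restricted to $\Lambda_B$, which is thick in $B$. For each $B$-cluster $\cC$, choose a set $U$ as above, by a measurable rule depending only on $\cC$ and $B$.

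Let $B'$ be a neighbour of $B$. A {\em piece} is a cluster of the graph restricted to $\Lambda_B\cap\Lambda_{B'}$ which is disjoint from $\cC$. Its weight is
\[
J(P)=\chi^{d/2-4}\sum_{v\in P}D_U(v).
\]
Put $\kappa=ac_1/6$. Call $\cC$ {\em useful} if, for each of the four neighbours $B'$,
\begin{equation}\label{useful}
\sum_{P\text{ thick in }B',\ J(P)\le b/\kappa}J(P)\ \ge\ \frac{2\kappa}g .
\end{equation}

{\em Step 1: a $B$-cluster of moderate energy is probably useful.} Add a vertex $x\in B$, and condition on its cluster $\cC$ in $\Lambda_B$. Suppose that $\cC$ is thick in $B$, and that
\begin{equation}\label{moderate}
\cE(\cC)\le a\kappa N\chi^2/2 .
\end{equation}
The pieces are then the clusters of a thinned graph, by (iii). Let $Y_1$ be the total weight of the pieces thick in $B'$, and $Y_2$ that of the pieces with $J>b/\kappa$.

If $D_U(v)>0$, then $v$ is within distance $2\ell$ of both blocks. Suppose that $\cC'(v)$ satisfies the event of lemma \ref{thick} for $B'$, and has at most $a\chi^2$ damaged vertices. Then at least $a\chi^2$ vertices of $B'$ remain connected to $v$ inside $\Lambda_B\cap\Lambda_{B'}$, so the piece of $v$ is thick in $B'$. By (i), lemma \ref{prune} and Markov's inequality,
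\[
\E[Y_1|\cC]\ge\frac1{g\chi}\Big(a\chi^2\,\frac{c_1}\chi-\frac{\la\chi\,\cE(\cC)}{Na\chi^2}\Big)\ge\frac{5\kappa}g .
\]
Comparing the thinned graph with the full one, we also have
\[
\E\Big[\sum_PJ(P)^2\,\Big|\,\cC\Big]\le\chi^{d-8}N\,\cE(U)\le\frac bg .
\]
Hence $\E[Y_2|\cC]\le\kappa/g$. By lemma \ref{var}, both $Y_1$ and $Y_2$ have conditional variance at most $b/g$. So, with conditional probability at least $1-Cg$, we have $Y_1\ge4\kappa/g$ and $Y_2\le2\kappa/g$ for all four neighbours. This implies \eqref{useful}.

{\em Step 2: counting vertices.} By \eqref{energy}, condition \eqref{moderate} fails with probability at most $CT/(N\chi)\le Cg/\chi$. The cluster of $x$ is thick with probability at most $1/(a\chi)$. So it is a useless $B$-cluster with probability at most $Cg/\chi$. By \eqref{count}, the expected number of vertices of $B$ lying in useless $B$-clusters is at most $C\chi^2$.

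On the other hand, the number of vertices of $B$ lying in some $B$-cluster has mean at least $c_1\chi^2/g$, by lemma \ref{thick}. Its variance is at most $N\ell^d\chi=\chi^4/g$, by lemma \ref{var}.

Put $\alpha=\min(a\kappa^2/b,\,c_1/2)$. Let $E_B$ be the event that more than $\alpha\chi^2/g$ vertices of $B$ lie in $B$-clusters, and at most $\alpha\chi^2/g$ lie in useless ones. Then $\PP(E_B)\ge1-Cg$, and on $E_B$ there is a useful $B$-cluster.

{\em Step 3: sprinkling.} Let $\cC$ be a useful $B$-cluster, and suppose that $E_{B'}$ holds. The pieces in \eqref{useful} are disjoint. Each has at least $a\chi^2$ vertices in $B'$, and is contained in a $B'$-cluster. So at most $\kappa^2/(bg)$ of them lie in useless $B'$-clusters, and these have total weight at most $\kappa/g$.

The others have total weight at least $\kappa/g$. Edges between them and $U$ are born at a total rate of at least
\[
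\frac{\chi^{4-d/2}}N\ \frac\kappa g=\kappa\chi .
\]
The probability that none is born during a further time $\delta=1/(g\chi)$ is at most $e^{-\kappa/g}$.

Call $B$ {\em open} if $E_B$ holds and, for every neighbour $B'$ for which $E_{B'}$ holds, every useful $B$-cluster is joined by an edge to a useful $B'$-cluster at time $\la+\delta$. The expected number of $B$-clusters is at most $N\ell^d\chi/(a\chi^2)^2=1/(a^2g)$. Therefore
\[
\PP(B\text{ is open})\ge1-Cg-\frac4{a^2g}\,e^{-\kappa/g}.
\]
These events have a finite range of dependence in the grid, determined by $R$ alone. For small $g$, there is therefore an infinite path of open blocks \cite{LSS}. Following useful clusters along this path gives an infinite cluster at time $\la+\delta$.
\end{proof}

\subsection{Position of the critical point}

Fix a value $g_1\le g_0$ small enough for theorem \ref{perc}. For large $N$, define $\la_0$ by $g(\la_0)=g_1$. It exists by \eqref{chidot} and proposition \ref{weak}. Then $\chi(\la_0)$ is a constant times $\eps^{-2}$, so there is a constant $t_0$ such that
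\begin{equation}\label{window}
\la_c-t_0\,\eps^2\le\la_0\le\la_c .
\end{equation}

\begin{corollary}
For large $N$,
\[
\frac cN\le\la_c-1\le C\,\frac{\ln N}N\quad(d=4),\qquad\qquad
\frac cN\le\la_c-1\le\frac CN\quad(d=5).
\]
\end{corollary}

\begin{proof}
By \eqref{chidot} and proposition \ref{weak},
\[
\la_0\le1+\int_0^{\la_0}\gamma\,d\la\le1+\frac CN\int_1^{\chi(\la_0)}\chi^{1-d/2}\,d\chi .
\]
With \eqref{window}, this gives the upper bounds. For the lower bounds, keep only the event that $v$ itself is deleted. For $\la\le1$, the left side of \eqref{loss} is then at least
\[
\chi^2\int D\,(1-e^{-\la D/N})\ge c\la\chi^2/N .
\]
Hence $1/\chi(1)\ge c/N$, and we conclude because $1/\chi$ is $1$-Lipschitz.
\end{proof}

For $d=5$, the shift of the critical point is thus of order $N$ times the width of the window. This is the linearly divergent counterterm.

\section{The continuum theory}

\subsection{Compactness}

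\begin{lemma}\label{compact}
Every sequence $N\to\infty$ has a subsequence, and there is $t_*\in[-t_0,0]$, such that $W_n^N(t)$ converges weakly to a finite measure $W_n(t)$ for all $n\ge2$ and all $t<t_*$. The measure $W_2(t)$ has a density in $L^{3/2}$ and a finite second moment. Moreover $X(t)\ge1/(t_*-t)$.
\end{lemma}

\begin{proof}
Let $X_N(t)=\eps^2\chi(\la_c+t\eps^2)$. The functions $1/X_N$ are nonincreasing and $1$-Lipschitz, and vanish at $0$. By \eqref{window}, they are bounded below by a positive constant at $-t_0$. Extract a locally uniform limit $1/X$, and let $t_*$ be its first zero. Then $1/X(t)\le t_*-t$.

For $t\le-t_0$, proposition \ref{weak} bounds $\eps^4m_2$ and $\eps^{2-d/3}\|K\|_{3/2}$ uniformly in $N$. These are the second moment and the $L^{3/2}$ norm of the function $\eps^{2-d}K(\cdot/\eps)$, which has the same weak limits as $W_2^N$. By \eqref{Kdot}, both grow at a logarithmic rate at most $2X_N$ in $t$. So they remain bounded for each $t<t_*$.

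The tree-graph bounds now show that, for each $n$, the measures $W_n^N(t)$ are bounded and tight. They increase with $t$. By \eqref{loop} and \eqref{tg}, their masses have derivative at most $C_nX_N^{2n-2}$. They are therefore locally Lipschitz in total variation, uniformly in $N$. A diagonal extraction over $n$ and rational $t$ finishes the proof.
\end{proof}

By \eqref{SW}, the $S_n^N$ also converge. We write $S_n(f)=S_n(f,\dots,f)$ for the limits.

\subsection{Hyperscaling inequality}

Hyperscaling inequalities exclude mean-field exponents for lattice percolation below six dimensions \cite{CC,Tasaki}. We need one which survives the limit $N\to\infty$. We adapt Hutchcroft's argument for the tightness of the largest cluster \cite{Hut1}. An extra step is required, because our BK inequality asks for vertex-disjoint witnesses.

\begin{lemma}\label{hyper}
There is an absolute constant $C$ such that, for $t<t_*$ and $f\in C_c(\R^d)$ with $0\le f\le1$,
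\[
S_3(f)^2\le C\,S_2(f)^3 .
\]
\end{lemma}

\begin{proof}
Let $M_N=\max_\cC\mu_\cC(f)$ and $Q_N=\sum_\cC\mu_\cC(f)^2$. Since $\E M_N^n\le S_n^N(f)$ for $n\ge2$, we may assume that $M_N$ converges in law, with all its moments, to a variable $M$.

Let $\Theta_N$ be the sum of $\eps^{16}\prod_{i=1}^4f(\eps x_i)$ over all distinct vertices $z,x_1,\dots,x_4$ such that the $x_i$ are joined to $z$ by paths which meet only at $z$. By (i) and (ii),
\[
\E\,\Theta_N\le N\eps^{16-d}\chi^4\|f\|_1=\eps^2X_N^4\|f\|_1\longrightarrow0 .
\]

Give each vertex $x$ the weight $\eps^4f(\eps x)$, and suppose that a cluster has weight at least $6h$. In a spanning tree, choose a vertex $z$ all of whose branches have at most half of the total weight. Let $w_1\ge w_2\ge\dots$ be the weights of these branches. Summing over ordered choices of four distinct branches gives
\[
\Theta_N\ge\Big(\sum_{j\ge4}w_j\Big)^4 .
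\]
So, outside an event of probability $o(1)$, the vertex $z$ and the branches $j\ge4$ have total weight at most $h$. Then $w_2+w_3\ge2h$, and thus $w_1\ge w_2\ge h$. The first two branches are vertex-disjoint, so by (ii)
\[
\PP(M_N\ge6h)\le\PP(M_N\ge h)^2+o(1).
\]
In the limit, $\PP(M\ge7h)\le\PP(M\ge h)^2$ for all $h>0$. Since $\E M^2\le S_2(f)$, iterating from $h=\sqrt{2S_2(f)}$ gives $\E M^4\le CS_2(f)^2$.

By lemma \ref{var}, $\E Q_N^2\le S_2^N(f)^2+S_4^N(f)$. Also $S_4^N(f)\le\E[M_N^2Q_N]$. By Cauchy--Schwarz,
\[
S_4(f)\le C\,S_2(f)\,\big(S_2(f)^2+S_4(f)\big)^{1/2}.
\]
Hence $S_4(f)\le CS_2(f)^2$. Finally $S_3(f)^2\le S_2(f)S_4(f)$.
\end{proof}

\subsection{Double scaling limit and the interacting theory}

We can now collect the results.

\begin{theorem}\label{main}
Let $2\le d\le5$, $\eps=N^{-1/(6-d)}$ and $\la=\la_c+t\eps^2$. Every sequence $N\to\infty$ has a subsequence, and there is $t_*\in[-t_0,0]$, such that all the correlators $S_n^N$, $n\ge2$, converge for all $t<t_*$. The limit has the following properties.
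\begin{enumerate}
\item The $S_n$ are symmetric, and invariant under all isometries of $\R^d$. The two-point measure has a density in $L^{3/2}$, and $0<V(t)\le1$.
\item It is asymptotically free. As $t\to-\infty$,
\[
|t|X\to1,\qquad V\to1,\qquad \frac{\xi^2}X\to\sigma^2,\qquad
\frac1X\hat W_2(k/\sqrt X)\to\frac1{1+\sigma^2|k|^2/2d}.
\]
\item It has a critical point: $X(t)\ge1/(t_*-t)$.
\item It is interacting. For all $t<t_*$,
\begin{equation}\label{inter}
\boxed{\ V^{2+d/2}\,X^3\le C\,\xi^d\ }
\end{equation}
In particular, the tree-level relations $V=1$ and $\xi^2=\sigma^2X$ cannot both hold, even up to bounded factors, along any sequence $t\uparrow t_*$.
\end{enumerate}
\end{theorem}

\begin{proof}
Lemma \ref{compact} gives the convergence, the density, and point 3. The symmetries hold for each $N$, and $V\le1$ follows from \eqref{tg}.

For $t\le-t_0$, proposition \ref{weak} applies, with $g=X_N^{3-d/2}$. The slope of $1/X_N$ lies between $-1$ and $-(1-\gamma)$. Since $\gamma\le1/10$, we get $X\to0$ as $t\to-\infty$. Since $\gamma\le Cg$, we then get $|t|X\to1$. The other limits of point 2 follow from proposition \ref{weak} and lemmas \ref{three} and \ref{free}, where the bound on $m_4$ ensures that second moments converge. As $W_3$ increases with $t$, it follows that $V>0$ for all $t<t_*$.

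To prove \eqref{inter}, note that $W_3$ is dominated by the tree with three edges $W_2$. Chebyshev's inequality gives
\[
W_3\big(\max(|y_2|,|y_3|)>h\big)\le4\xi^2X^3/h^2 .
\]
Choose $h^2=8\xi^2/V$, so that the right side is $|W_3|/2$. Take $0\le f\le1$, equal to $1$ on the ball of radius $2h$, and supported in the ball of radius $3h$. By \eqref{SW},
\[
S_3(f)\ge c\,h^dVX^3,\qquad S_2(f)\le C\,h^dX .
\]
Lemma \ref{hyper} gives $V^2X^3\le Ch^d$, which is \eqref{inter}. The last assertion follows because $X\to\infty$ and $d<6$.
\end{proof}

\section{Conclusion}

We have shown that spread-out continuum percolation has interacting, Euclidean invariant scaling limits in dimensions 4 and 5. The loop equation controls the regime where $g$ is small. The block argument places the critical point within $O(\eps^2)$ of that regime, and the hyperscaling inequality shows that the limit departs from the tree-level theory.

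Three questions are left open. We have not shown that the limit is independent of the subsequence, or of the shape of $D$. We have not shown that $t_*=0$: the critical point of the limit is only known to lie at a bounded rescaled distance from $\la_c$. Finally, we used the rotation invariance of the model, both in proposition \ref{weak} and for the symmetry of the limit, so lattice models need a further argument.

\end{document}
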